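\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bk}{\Bbbk}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\gm}{\mathbf{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\low}{low}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Iso}{Iso}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[The exact stable range]{The exact stable range for general linear groups of finite fields}
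\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\geq5$ be prime. We determine the lowest positive degree in which $\GL_n(\bF_q)$ has non-zero mod $p$ homology, for every $n$ when $q=p$, and for every $n\geq 2p(q+1)-1$ when $q$ is a higher power of $p$. The answer is a quasi-linear function of $n$ with period $p(q+1)$. The proof compares the cohomology of Frobenius kernels in rank $n$ and in large rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bF_q$ be a field with $q=p^r$ elements. Quillen \cite{Q} calculated the homology of $\GL_n(\bF_q)$ at all primes other than $p$, and showed that at $p$ nothing of positive degree survives as $n\to\infty$. The stable range for these groups is therefore measured by the number
\[\delta_q(n):=\min\{d>0\mid H_d(\GL_n(\bF_q);\bF_p)\neq0\}.\]

Maazen \cite{Ma} gave a lower bound for it of slope $1/2$ in $n$, and for $q\neq2$ Quillen gave one of slope $1$ (see \cite{SW}). Galatius, Kupers and Randal-Williams \cite[Theorem A]{GKRW} proved that for $q\neq2$
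\begin{equation}\label{eq:GKRW}
H_d(\GL_n(\bF_q),\GL_{n-1}(\bF_q);\bF_p)=0\quad\text{for }d<n+r(p-1)-2,
\end{equation}
whence $\delta_q(n)\geq n+r(p-1)-2$. Friedlander and Parshall \cite{FP1} showed that $\delta_q(n)\geq r(2p-3)$. This is an equality for $2\leq n\leq p$, by work of Bendel--Nakano--Pillen \cite{BNP} and Sprehn \cite{Sp}. In larger rank, the classes of Lahtinen and Sprehn \cite{LS} give $\delta_q(p^a)\leq r(2p^a-2p^{a-1}-1)$. For $q=2$, Wang \cite{W} has used the methods of \cite{RW} to show that the slope $2/3$ obtained in \cite{GKRW} is optimal.

\subsection{Homological stability}
Our main result is a formula for $\delta_q(n)$.

\begin{MainThm}\label{thm:main}
Let $q=p^r$ with $p\geq5$, and write $n+1=(q+1)e+i$ with $0\leq i\leq q$. Suppose that $e\geq1$ if $r=1$, and that $e\geq2p$ if $r>1$. Then
\[\delta_q(n)=\begin{cases}
2(q-1)e+2i-1&\text{if } i\leq q-2,\\
2(q-1)(e+1)-1&\text{if } i\geq q-1\text{ and }p\nmid e+1,\\
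2(q-1)(e+1)-2&\text{if } i\geq q-1\text{ and }p\mid e+1.
\end{cases}\]
\end{MainThm}

Together with Sprehn's theorem this gives $\delta_p(n)$ for all $n$ and all $p\geq5$. For instance $\delta_p(p+1)=2p-1$, and over $\bF_5$ we find
\[\begin{array}{c|cccccccccccccc}
n&2\text{--}5&6&7&8&9&10&11&12&\cdots&26&27&28&29&30\\\hline
\delta_5(n)&7&9&11&13&15&15&15&17&\cdots&37&38&38&39&41
\end{array}\]
For the relative groups, \eqref{eq:GKRW} is improved as follows.

\begin{MainCor}\label{cor:rel}
Let $q=p^r$ with $p\geq5$. For every $n\geq1$,
\[H_d(\GL_n(\bF_q),\GL_{n-1}(\bF_q);\bF_p)=0\quad\text{for }d<\tfrac{2(q-1)}{q+1}\,n.\]
If Theorem \ref{thm:main} applies to $n-1$, and $n\not\equiv-1,-2 \bmod (q+1)$, then the first non-zero relative group lies in degree exactly $2n-4\lfloor n/(q+1)\rfloor$.
\end{MainCor}

This falls short of a complete answer in two ways. We do not treat the primes $2$ and $3$. For $r>1$ we obtain only a lower bound in the finitely many ranks $p<n<2p(q+1)-1$.

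\subsection{The method}
We start from the idea of Bendel, Nakano and Pillen \cite{BNP}: induce from the finite group to the algebraic group, and use the good filtration of the coordinate ring. This leads to the groups $\Ext^*_{\GL_n}(\Delta_\lambda^{(1)},\nabla_\nu)$, which they study when $p>n$. Here $n$ is large, and we estimate instead how far these groups are from their stable values. The use of bifunctors and invariant theory for stable calculations is due to Franjou--Friedlander \cite{FF} and Touz\'e \cite{Tou}.

We split $\nabla_\nu$ into a part made of Frobenius twists and a part which in large rank is acyclic for the Frobenius kernel. The first part is controlled by the geometry of a Grassmannian (Section \ref{sec:estimates}), and the second by Lie algebra cohomology (Section \ref{sec:kernel}). Only a few terms remain (Section \ref{sec:vanishing}), and we compute them from the first few syzygies of determinantal ideals (Section \ref{sec:sharp}).

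\setcounter{tocdepth}{1}
\tableofcontents

\section{Recollections on representations and polynomial functors}

Throughout, $p\geq5$ and $\bk$ is an algebraic closure of $\bF_p$. Representations of algebraic groups are rational, and our reference for them is \cite{J}.

\subsection{Glossary and some standard facts}

\begin{enumerate}[$\bullet$]
\item $\low X$ is the lowest degree in which a cochain complex $X$ has cohomology. We say $X$ is \emph{built from} some complexes if they are the quotients of a filtration of $X$ which is either increasing and exhaustive, or finite in each bounded range of degrees.
\item A weight $\gamma\in\bZ^n$ has \emph{size} $|\gamma|=\sum_x\max(\gamma_x,0)$, and its \emph{length} $\ell(\gamma)$ is the number of non-zero entries. If $f$ is convex then $\sum_xf(\gamma_x)$ is monotone for the dominance order on dominant weights.
\item A pair of partitions $\lambda=(\alpha;\beta)$ stands for the dominant weight with positive entries $\alpha$ and negative entries $-\beta$. Unless stated otherwise $|\alpha|=|\beta|$. We put $\lambda^*=(\beta;\alpha)$ and $\omega_m=(1^m;1^m)$. The induced and Weyl modules $\nabla_\lambda$ and $\Delta_\lambda$ of $\GL_n$ are zero if $\ell(\lambda)>n$.
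\item We say $(d,\lambda)$ \emph{occurs} in $X$ if $\Ext^d(\Delta_\lambda,X)\neq0$. In that case $H^{\leq d}(X)$ has a weight $\geq\lambda$. A bounded below complex is built from the $\nabla_\lambda[-d]$ for which $(d,\lambda)$ occurs.
\item \emph{Functors} are strict polynomial functors \cite{FS}, and $I$ is the identity functor. A \emph{bifunctor} has two covariant variables, and \emph{degree $m$} means bidegree $(m,m)$. A bifunctor $B$ gives a $\GL(V)$-module $B(V,V^*)$, whose dual comes from $B^\sharp(C,C')=B(C'^*,C^*)^*$. We put $\fg=I\boxtimes I$ and $M_m=\Lambda^m\boxtimes\Lambda^m$.
\item A complex of (bi)functors is \emph{$p^j$-divisible} if all weights of its cohomology are divisible by $p^j$.
\item $S_{C,C'}$ is the bifunctor $S(-\otimes C')\boxtimes S(-\otimes C)$. Its weight spaces in $(C,C')$ are the standard injectives $S^\mu\boxtimes S^{\mu'}$. An additive functor on injectives is determined by its value $\Theta(C,C')$ on $S_{C,C'}$, and its derived functor is $B\mapsto\RHom(B^\sharp,\Theta)$.
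\end{enumerate}

We use the following facts.

\begin{enumerate}[(R1)]
\item \emph{Good} modules, those filtered by induced modules, have no higher cohomology. They are closed under tensor products and cokernels of injections, and their multiplicities can be computed in characteristic zero. The corresponding statements hold for (bi)functors.
\item $S(C\otimes C')$ has the Cauchy filtration, with quotients $\nabla_\kappa\boxtimes\nabla_\kappa$. Those with $\ell(\kappa)>n$ make up the ideal $I_{n+1}$ generated by the minors of size $n+1$, and the $\GL_n$-invariants of $S_{C,C'}$ are $S(C\otimes C')/I_{n+1}$ \cite{ABW,DP}.
\item By the sum--diagonal adjunction, $\RHom(\Delta_\kappa,\nabla_\rho\otimes F)=\RHom(\Delta_{\kappa/\rho},F)$. For the same reason there are no Ext groups, in either direction, between a $p^j$-divisible functor and $F_1\otimes F_2$ unless $p^j$ divides $\deg F_1$.
\item $\Ext^*(\Lambda^{qu},\Lambda^{u(r)})$ is $\bk$ in degree $(q-1)u$, and $\Ext^*(I^{(r)},I^{(r)})$ is $\bk$ in each of the degrees $0,2,\ldots,2q-2$. In large rank, the cohomology of $S_{C,C'}^{(1)}$ is the symmetric algebra on $C\otimes C'\otimes\Ext^*(I^{(1)},I^{(1)})$ \cite{FS,FFSS}.
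\item $S^{k(r)}$ has a finite coresolution by sums of $S^\mu$ with $\ell(\mu)\leq q$ \cite{Tr}.
\end{enumerate}

\subsection{Levels}
Say that a complex of functors has \emph{level} $\geq c$ if $d\geq\ell(\kappa)+c$ whenever $(d,\kappa)$ occurs in it. Let $\cC(V)$ be the Hochschild complex of the vector group $\operatorname{Spec}S(V)$, and $\overline\cC(V)$ that of its Frobenius kernel. A subscript $w$ denotes the part of polynomial degree $w$. The cohomology of $\cC$ is exterior on the $V^{(j)}$, $j\geq0$, in degree $1$, and polynomial on the $V^{(j)}$, $j\geq1$, in degree $2$. That of $\overline\cC$ is $\Lambda(V)\otimes S(V^{(1)})$.

\begin{lemma}\label{lem:level}\mbox{}
\begin{enumerate}[(i)]
\item Levels add under tensor products and are preserved by Frobenius twist. A functor of degree $m$ has level $\geq-m$, and level $\geq-m/p$ if it is $p$-divisible.
\item If $(d,\kappa)$ occurs in $\nabla_\alpha^{(r)}$ then $\ell(\kappa)\leq q\ell(\alpha)$.
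\item $\cC$ and $\overline\cC$ have level $\geq0$, and $\overline\cC_w$ has level $\geq1$ for $w\geq p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Additivity is the Littlewood--Richardson rule. The cokernel of $\nabla_\alpha\to S^\alpha$ is good with factors $>\alpha$, so $\nabla_\alpha$ is built from $S^\mu[-c]$ with $c\geq0$ and $\ell(\mu)\leq\ell(\alpha)$. With (R5) this gives (ii), and it reduces (i) to showing that $S^{k(1)}$ has level $\geq-1$. Now $S(V^{(1)})$ is the derived invariants of the Frobenius kernel acting on $S(V)$ by translation. So $S^{k(1)}$ is built from $S^a\otimes\Lambda^b\otimes S^{c(1)}[-b-2c]$ with $a+b+pc=pk$. By induction the terms with $c<k$ have level $\geq-1$. The remaining term $S^{k(1)}[-2k]$ has higher level than $S^{k(1)}$, so (i) follows.

By (i), all terms in the cohomology of $\cC$ and $\overline\cC$ have level $\geq0$, and for $\overline\cC_w$ all but $\Lambda^w[-w]$ have level $\geq1$. It remains to see that for $w\geq p$ the identity of $\Lambda^w$ does not lift to a map $\Lambda^w[-w]\to\overline\cC_w$. The normalised complex $\cC_p$ consists of injectives, and only its last term $I^{\otimes p}$ receives a map from $\Lambda^p$. As $\overline\cC_p$ is the cone of $I^{(1)}[-1]\to\cC_p$, it follows from (R4) that $\Ext^{p+1}(\Lambda^p,\overline\cC_p)=0$. But the cohomology of $\overline\cC_p$ shows that $\RHom(\Lambda^p,\overline\cC_p)$ lies in degrees $p$ and $p+1$ and has Euler characteristic $0$. So it vanishes, and hence so does $\RHom(\Lambda^w,\overline\cC_p\otimes\overline\cC_{w-p})$. The comultiplication $\overline\cC_w\to\overline\cC_p\otimes\overline\cC_{w-p}$ is non-zero on $H^w$, so there is no lift.
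\end{proof}

\subsection{Relative cohomology}
Fix $n$, and put
\[h:=n+1.\]
Let $N\equiv n \bmod p$ be large compared with $n$ and with the degrees and sizes under discussion. A \emph{pair} $X$ consists of complexes $X_N$ of $\GL_N$-modules and $X_n$ of $\GL_n$-modules, with a $\GL_n$-map $X_N\to X_n$. We set
\[\cH(X):=\RG(\GL_N;X_N),\qquad \Rel(X):=\operatorname{fib}\big(\cH(X)\to\RG(\GL_n;X_n)\big).\]
Bifunctors give pairs by projecting both variables, and so do the modules $\nabla_\lambda$. By (R1) and (R2) we have $\Rel(B)\simeq\RHom(B^\sharp,I_{n+1}/I_{N+1})$. This vanishes if $\deg B\leq n$, and it has the following consequence, valid for any two ranks $n\leq N$.

\begin{lemma}\label{lem:minors}
$\Rel(F\boxtimes F')$ is built from the complexes $\RHom(\Delta_\kappa,F)\otimes\RHom(\Delta_\kappa,F')$ with $n<\ell(\kappa)\leq N$. This also holds for $n<0$, if the term of rank $n$ is read as zero.\qed
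\end{lemma}

For a good bifunctor $B$ of degree $m$, let $T(B)$ be the quotient of $B(V,V^*)$ by its largest submodule with weights of size $<m$. This is a pair, it is exact in good $B$, and $T(\nabla_\alpha\boxtimes\nabla_\beta)=\nabla_{(\alpha;\beta)}$. We extend $T$ to complexes using injective resolutions.

\begin{lemma}\label{lem:koszul}
In degree $m$ with $2m\leq h$, the pair $T(S_{C,C'})$ is resolved by the Koszul complex $\Lambda^\bullet(C\otimes C')\otimes S_{C,C'}$. Hence for $B$ of degree $m$ the fibre of $B\to T(B)$ is built from shifts of bifunctors of smaller degree.
\end{lemma}

\begin{proof}
We may take $C$ and $C'$ of dimension $m$. In rank $\geq2m-1$ the $m^2$ pairings form a regular sequence, by a dimension count. The quotient by them is good by (R1), and has the character of the traceless tensors in characteristic zero. The ideal has weights of size $<m$, so the quotient is $T(S_{C,C'})$.
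\end{proof}

We abbreviate
\[\cE_n(\nu,\lambda):=\RHom_{\GL_n}(\Delta_\lambda^{(1)},\nabla_\nu),\qquad\Rel(\nu,\lambda):=\Rel(\nabla_\nu\otimes\nabla_{\lambda^*}^{(1)}).\]
Both vanish unless $\nu\leq p\lambda$, and so unless $|\nu|\leq p|\lambda|$. Thus Lemma \ref{lem:koszul} gives
\begin{equation}\label{eq:stable}
\Rel(\nu,\lambda)=0\quad\text{if }|\nu|+p|\lambda|\leq n.
\end{equation}

\begin{lemma}\label{lem:walks}
If $B$ has degree $j$ and $\ell(\kappa)+j+|\nu|-|\kappa|\leq n$, then $\Rel(B\otimes\nabla_\nu\otimes\nabla_{\kappa^*})=0$.
\end{lemma}

\begin{proof}
We may assume that $B$ is good. The coefficient module is then good, and is the quotient of a good bifunctor by a good submodule. By Lemma \ref{lem:minors}, restriction from rank $N$ to rank $n$ is therefore onto on invariants. So it suffices to compare dimensions, which we may do in characteristic zero and for $B=\fg^{\otimes j}$. By Pieri's rule the dimension counts certain walks from $\nu$ to $\kappa$, with $2j$ steps each adding or removing a box, through weights of length at most the rank. Such a walk removes $j+|\nu|-|\kappa|$ boxes, so the length never exceeds $n$.
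\end{proof}

\section{General linear groups of finite fields as a filtered complex}\label{sec:filtration}

Take vector spaces $V_s$ of dimension $n$, for $s\in\bZ/r$. By Lang's theorem, $\prod_s\GL(V_s)$ acts transitively on the affine variety $\prod_s\Iso(V_{s-1}^{(1)},V_s)$, with stabiliser $\GL_n(\bF_q)$. Hence
\[\RG(\GL_n(\bF_q);\bk)\simeq\RG\Big(\prod_s\GL(V_s);\bigotimes_s\bk[\Iso(V_{s-1}^{(1)},V_s)]\Big).\]
Let $R$ be the fibre of restriction from rank $N$ to rank $n$. By Quillen's vanishing theorem and stability, for $N$ large we have
\begin{equation}\label{eq:delta}
\low R=\delta_q(n)+1.
\end{equation}

Filter $\bk[\Iso(W,V)]$ by total degree in the entries of a matrix and of its inverse. This is compatible with restriction. It is a coarsening of the Donkin--Koppinen filtration \cite[II.4.20]{J}, with $\nabla_{(\alpha;\beta)}(V)\otimes\nabla_{(\beta;\alpha)}(W)$ in degree $|\alpha|+|\beta|$: this factor is spanned by the matrix coefficients of a tensor product of exterior powers of that degree. The action of the centre of $\prod_s\GL(V_s)$ shows that only factors with $|\alpha|=|\beta|$ contribute to cohomology. Those of size $m$ make up the module obtained from
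\begin{equation}\label{eq:edge}
S^m(V\otimes W^*)\otimes S^m(V^*\otimes W)
\end{equation}
by applying $T$ both in $(V,V^*)$ and in $(W,W^*)$. This description makes sense even when $\dim V\neq\dim W$.

We obtain subcomplexes $R_{\leq\gm}$ of $R$ and graded pieces $R_\gm$, indexed by sequences of sizes $\gm=(m_0,\ldots,m_{r-1})$ ordered termwise. Up to cyclic rotation of the indices, $R_\gm$ is built from the complexes
\begin{equation}\label{eq:terms}
\Rel(\lambda^0,\lambda^1)\otimes\bigotimes_{s=1}^{r-1}\cE_{n_s}(\lambda^s,\lambda^{s+1}),\qquad|\lambda^s|=m_s,\quad n_s\in\{n,N\},
\end{equation}
where $\lambda^r=\lambda^0$. In particular $R_\gm=0$ unless all the numbers
\[z_s:=m_{s+1}-m_s/p\]
are non-negative. Lemma \ref{lem:absolute} below gives $\low R_\gm\geq2(1-1/p)\sum_sm_s$ for every $N$. So in a given range of degrees only finitely many $\gm$ matter, and one $N$ serves for all of them.

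\section{Two estimates for Frobenius twisted Ext groups}\label{sec:estimates}

\subsection{An absolute estimate}

\begin{lemma}\label{lem:absolute}
In any rank,
\begin{align}
\low\cE(\nu,\lambda)&\geq\ell(\nu)-\ell(\lambda)+2|\lambda|-2|\nu|/p,\label{eq:A1}\\
\low\cE(\nu,\lambda)&\geq\ell(\nu)+2|\lambda|-4|\nu|/p.\label{eq:A2}
\end{align}
\end{lemma}

\begin{proof}
Suppose there is cohomology in degree $d$. Pass to the Borel subgroup, and then use the Hochschild--Serre and May spectral sequences for its Frobenius kernel. We find a weight $\gamma$, whose dominant conjugate is $\geq\lambda$, with
\[p\gamma=\nu+(\text{a sum of $a$ positive roots})+p\,(\text{a sum of $b$ positive roots}),\qquad a+2b\leq d.\]
Put $f_1(t)=\max(|t|-1,0)$ and $f_2(t)=|t|$. These are convex, so it is enough to prove for $\epsilon=1,2$ that
\[a+2b\geq\sum_x\big([\nu_x\neq0]-\epsilon|\nu_x|/p+f_\epsilon(\gamma_x)\big).\]
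They are also $1$-Lipschitz, so we may assume $b=0$.

Let each of the $a$ roots $e_x-e_y$ pay $\epsilon/p$ to both $x$ and $y$, except that $y$ receives $1-\epsilon/p$ if $\nu_y>0$, and $x$ receives $1-\epsilon/p$ if $\nu_x<0$. As $\nu$ is dominant these exceptions exclude each other, so a root pays at most $1$ in total. An index with $\nu_x=0$ meets at least $p|\gamma_x|$ roots, and so receives enough. If $\nu_x>0$ and $k$ of the roots are negative at $x$, then $x$ receives $k+\epsilon\gamma_x-\epsilon\nu_x/p$. This is enough if $\gamma_x\geq1$. It is also enough if $\gamma_x\leq0$, since then $k\geq1+p|\gamma_x|$. The case $\nu_x<0$ is symmetric.
\end{proof}

\subsection{A relative estimate}

\begin{proposition}\label{prop:relative}
We have
\[\low\Rel(\nu,\lambda)\geq\max\big(2h,\ h+2|\lambda|-2|\nu|/p\big)-\ell(\nu)-\ell(\lambda).\]
\end{proposition}

\begin{proof}
Write $\nu=(\alpha;\beta)$ and $\lambda=(\alpha';\beta')$, and let $a,b,a',b'$ be the lengths of these four partitions. Let $\mathsf P$ be the stabiliser of a subspace $K\subset V$ of codimension $a$. By Kempf's vanishing theorem, $\nabla_\nu$ is the derived induction from $\mathsf P$ of $\nabla_\alpha(V/K)\otimes\nabla_\beta(K^*)$. Likewise $\nabla_{\lambda^*}$ is the cohomology of the bundle $\nabla_{\beta'}(V/A)\otimes\nabla_{\alpha'}(A^*)$ on the Grassmannian of $a'$-dimensional subspaces $A$. We filter the latter by local cohomology along the $\mathsf P$-orbits, as in \cite{Ke}.

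An orbit is determined by the rank $t$ of $A\to V/K$. Choose a decomposition
\[V=V_1\oplus V_2\oplus V_3\oplus W,\qquad K=V_3\oplus W,\qquad A=V_1\oplus V_3,\]
so that $V_1,V_2,V_3$ have dimensions $t$, $a-t$, $a'-t$. The normal space to the orbit is $\mathcal N=V_2\otimes V_3^*$. Let $\mathsf T$ be the diagonal torus for a choice of bases of $V_1,V_2,V_3$, and put $\mathsf L=\mathsf T\times\GL(W)$. Let $\mathsf Q=\mathsf L\ltimes\mathsf U$ be the subgroup of the stabiliser of $A$ in $\mathsf P$ which is triangular on these three subquotients. Let $\mathsf H$ be the product of $\mathsf Q$ and the Frobenius kernel of $\mathsf P$. Then $\cE(\nu,\lambda)$ is built from complexes $\RG(\mathsf H;\Xi)[-\dim\mathcal N]$, where as an $\mathsf L$-module
\begin{multline*}
\Xi=\nabla_\alpha(V_1\oplus V_2)\otimes\nabla_\beta(V_3^*\oplus W^*)\\
\otimes\big(\nabla_{\beta'}(V_2\oplus W)\otimes\nabla_{\alpha'}(V_1^*\oplus V_3^*)\otimes\Gamma^j\mathcal N\otimes\det\mathcal N\big)^{(1)}.
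\end{multline*}

Resolve the trivial $\mathsf H$-module by $\bk[(\mathsf H/\mathsf L)^{\bullet+1}]$, and filter this by powers of the ideal of the diagonal. In each cosimplicial degree only finitely many steps contribute, because the centre of $\mathsf L$ has finite-dimensional weight spaces on $\bk[(\mathsf H/\mathsf L)^{\bullet}]$. The associated graded is induced from the Hochschild complex $\mathcal K$ of the tangent cone of $\mathsf H/\mathsf L$, regarded as an additive group scheme. So $\RG(\mathsf H;\Xi)$ is built from $\RG(\GL(W);(\Xi\otimes\mathcal K)^{\mathsf T})$. The complex $\mathcal K$ is a tensor product of factors $\cC(x\otimes y^*)$ or $\overline\cC(x\otimes y^*)$, where $x\neq y$ run over $W$ and the basis lines. There is no factor with $x\subset K$ and $y\not\subset K$. The factors with $x\subset A$ and $y\not\subset A$ are of type $\overline\cC$.

Passing from rank $N$ to rank $n$ changes only $W$. Indeed, the smaller Grassmannian meets the orbit transversally if $w:=n-a-a'+t$ is non-negative, and misses it otherwise. Fix a $\mathsf T$-weight in each tensor factor of $\Xi\otimes\mathcal K$, with sum zero, and apply Lemma \ref{lem:minors} in rank $w$. The factors of $\Xi$ have level $\geq-b'$ in $W$ and level $\geq-b$ in $W^*$.

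The weight of $\Xi$ at a line $y\subset V_2$ is positive. So some factor $(x,y)$ with $x\subset V_1\oplus V_2$ has non-zero weight, and it lies in degrees $\geq1$. The weight of $\Xi$ at a line $x\subset V_3$ is at most $-p$. So either some factor $(x,y)$ with $y\subset V_3$ has non-zero weight, or the factor $(x,W)$ has weight $\geq p$ and hence level $\geq1$ by Lemma \ref{lem:level}. All these factors are distinct. The relative cohomology therefore starts no lower than
\[2(w+1)-b-b'+(a-t)+(a'-t)=2h-\ell(\nu)-\ell(\lambda).\]

For the other bound, the total weight of $\Xi$ on $A$ is at most $|\nu|-p|\lambda|$. It must be cancelled by factors $(x,y)$ with $x\subset A$ and $y\not\subset A$. These are of type $\overline\cC$, so together they lie in degrees $\geq2|\lambda|-2|\nu|/p$, and they involve $W$ only through $W^*$. In Lemma \ref{lem:minors} the covariant variable contributes a further $w+1-b'\geq h-\ell(\nu)-\ell(\lambda)$.
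\end{proof}

\section{Cohomology of the Frobenius kernel}\label{sec:kernel}

\subsection{Large rank}
For a complex of bifunctors $B$, define another by
\[\Psi B(C,C'):=\cH\big(T(S_{C,C'})\otimes T(B)^{(1)}\big),\]
and let $\Psi_mB$ be its part of degree $m$.

\begin{lemma}\label{lem:psi}\mbox{}
\begin{enumerate}[(i)]
\item If $B$ is $p^j$-divisible, $j\geq0$, then $\Psi B$ is $p^{j+1}$-divisible. If $B$ has degree $m$ then $\Psi_{pm}B\simeq B^{(1)}$.
\item $\Psi S_{D,D'}\simeq S_{D,D'}^{(1)}\otimes Q(D,D')$, where the part $Q_t$ of degree $t$ has lowest cohomology $S^t\fg$, in degree $2t$.
\item If $B$ is $p$-divisible of degree $m>|\mu|$, then $\cH(T(B)\otimes\fg^{\otimes j}\otimes\nabla_\mu)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $V=C\oplus V_0\oplus C'^*$ and restrict to $\GL(V_0)$. Evaluate $S_{C,C'}$ at the inclusions $C\to V$ and $C'\to V^*$, where the pairings vanish. Project $V$ to $C\oplus V_0$ and $V^*$ to $C'\oplus V_0^*$. For any bifunctor $X$ this defines a map
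\begin{equation}\label{eq:contract}
\cH(T(S_{C,C'})\otimes X)\longrightarrow\cH\big(X(C\oplus-,C'\oplus-)\big).
\end{equation}
For $X=S_{D,D'}$, (R2) and Lemma \ref{lem:koszul} identify it with the isomorphism
\[S\big((C\oplus D)\otimes(C'\oplus D')\big)/(C\otimes C')\cong S(C\otimes D')\otimes S(D\otimes C')\otimes S(D\otimes D').\]
So it is an equivalence for all $X$. The projections preserve the canonical element of $V\otimes V^*$, so we may apply \eqref{eq:contract} to the twist of the Koszul complex of Lemma \ref{lem:koszul}. This gives
\[\Psi B(C,C')\simeq\cH\big(T(B(C^{(1)}\oplus-,C'^{(1)}\oplus-))^{(1)}\big),\]
and (i) follows. So does (ii), with $Q=\cH(T(S_{D,D'})^{(1)})$: the Koszul complex removes the generators of degree $0$ from the symmetric algebra in (R4).

In (iii) we may replace $\nabla_\mu$ by a bifunctor $B_1$ of degree $<m$. For $X=\fg^{\otimes j}\otimes B_1$, the part of degree $m$ of the right side of \eqref{eq:contract} is a direct sum of complexes having $C$ as a tensor factor. Now use (R3).
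\end{proof}

\subsection{Splitting off the Frobenius twists}
Call $S^\mu\boxtimes S^{\mu'}$ \emph{indivisible} if $(\mu,\mu')$ is not divisible by $p$. Taking indivisible weight spaces is an exact functor, and its exact right adjoint takes values in sums of indivisible injectives. The cosimplicial resolution of this adjunction gives a natural triangle
\[B'\longrightarrow B\longrightarrow B'',\]
in which $B'$ is $p$-divisible and $B''$ is a complex of sums of indivisible injectives in degrees $\geq0$. Taking $B=\nabla_\alpha\boxtimes\nabla_\beta$ and applying $T$, we get a triangle of pairs $\nabla'_\nu\to\nabla_\nu\to\nabla''_\nu$, where $\nu=(\alpha;\beta)$. Put $m=|\nu|$.

\begin{lemma}\label{lem:twisted}
We have $\nabla'_\nu=0$ unless $p\mid m$, and
\[\low\Rel(\nabla'_\nu\otimes\nabla_{\lambda^*}^{(1)})\geq\ell(\nu)-\ell(\lambda)-4m/p+\max\big(2h,\ h+2|\lambda|-2m/p\big).\]
\end{lemma}

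\begin{proof}
Let $F$ be the lowest cohomology of $B'$, in degree $c$. As $F$ is $p$-divisible, $\RHom(F,B'')=0$, and so $\Ext^c(F,B)\neq0$. Lemma \ref{lem:level}(i), applied to $F^\sharp$ in both variables, gives $c\geq\ell(\nu)-2m/p$. By the same lemma, $\nabla'_\nu$ is then built from $\nabla_\mu[-d]$ with $|\mu|=m$ and $d\geq\ell(\nu)+\ell(\mu)-4m/p$. Apply Proposition \ref{prop:relative}.
\end{proof}

\subsection{The acyclic part}
Let $G_1$ denote the Frobenius kernel of $G=\GL(V)$. We need the spectral sequence of Friedlander and Parshall \cite{FP2} in the following form. For a bounded below complex $X$ of $G$-modules, $\RG(G_1;X)^{(-1)}$ has a descending filtration with quotients
\begin{equation}\label{eq:FP}
S^j\fg\otimes L[-2j]\quad(j\geq0),\qquad\text{where }H^*(L)=H^*(\operatorname{Lie}G;X)^{(-1)}.
\end{equation}
Indeed, the d\'ecalage of the May filtration on the Hochschild complex has quotients $S^j\fg^{(1)}[-2j]$ tensored with the Chevalley--Eilenberg complex $\Lambda^\bullet\fg\otimes X$. To untwist these we apply the Frobenius contraction $\Hom_{G_1}(\mathrm{St},\mathrm{St}\otimes-)^{(-1)}$ (see \cite{GK}), which is exact and satisfies the projection formula for twisted modules.

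Now take $X=\nabla''_\nu$. By Lemma \ref{lem:psi}(i) with $j=0$, we have $\cH(X\otimes\nabla_{\lambda^*}^{(1)})=0$. Let
\[Y:=\RG(G_1;X_n)^{(-1)}[-1],\quad\text{so that}\quad\RHom(\Delta_\lambda,Y)\simeq\Rel(X\otimes\nabla_{\lambda^*}^{(1)}),\]
and shift $L$ in the same way. Put
\[l:=\lceil(h-m)/p\rceil,\qquad x:=pl+m-h,\qquad d_0:=2(p-1)l-x=2h-2m-2l+x.\]

\begin{proposition}\label{prop:acyclic}\mbox{}
\begin{enumerate}[(i)]
\item If $(d,\lambda)$ occurs in $Y$ then $|\lambda|\geq l$.
\item Every weight $\gamma$ of $H^d(L)$ satisfies $d\geq h-m+p|\gamma|-\ell(\gamma)$.
\item $Y$ and $L$ have no cohomology below degree $d_0$. The weights of $H^{d_0+c}(L)$ have size $\leq l+c/3$, and those of $H^{d_0+c}(Y)$ have size $\leq l+c/2$.
\item If $(d,\mu)$ occurs in $L$ and $\nabla_\lambda$ is a factor of $S^j\fg\otimes\nabla_\mu$, then
\[d+2j+\ell(\lambda)\geq2h-2m+x+(|\lambda|-l)+j+4\max(|\mu|-l,0).\]
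\item If $(d,\lambda)$ occurs in $Y$ then $d+\ell(\lambda)\geq2h-2m+x+2(|\lambda|-l)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) is \eqref{eq:stable}.

For (ii), the weights of $H^d(G_1;X_N)$ have size bounded independently of $N$. So these groups vanish in any given range of degrees once $N$ is large, and by \eqref{eq:FP} so does the Lie algebra cohomology of $X_N$. Suppose (ii) fails, and take $d$ minimal. The function $p|\gamma|-\ell(\gamma)$ is a sum of convex functions of the entries, so every dominant weight above a counterexample is a counterexample. Take a maximal one $\mu$ in $H^d(L)$. Then $\Delta_\mu$ maps non-trivially to $H^d(L)$ and has no Ext groups into the lower cohomology. Hence
\[H^d\Rel\big(\Lambda^\bullet\fg\otimes X\otimes\nabla_{p\mu^*}\big)\neq0.\]
By Lemma \ref{lem:walks}, the term $\Lambda^j\fg$ contributes only if $j\geq h-m+p|\mu|-\ell(\mu)$, and it contributes only in degrees $\geq j$. This is a contradiction.

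For (iii), $Y$ and $L$ have the same lowest cohomology, and by (i) it has a weight of size $\geq l$. Since $\ell(\gamma)\leq2|\gamma|$, part (ii) gives $d\geq d_0+(p-2)(|\gamma|-l)$. The claims follow from this, \eqref{eq:FP}, and $p\geq5$.

For (iv), put $\Phi(d,\mu)=d+\ell(\mu)-|\mu|$ and $\Phi_0=h-m+(p-1)l$. Adding a root to $\mu$ changes $\ell(\mu)-|\mu|$ by at most $1$. By (ii), every $(d,\mu)$ occurring in $L$ satisfies
\begin{equation}\label{eq:Phi}
\Phi(d,\mu)\geq\Phi_0+(p-1)(|\mu|-l).
\end{equation}
We claim that it also satisfies $\Phi(d,\mu)\geq\Phi_0$. If not, take a counterexample with $d$ minimal. Then $|\mu|<l$ by \eqref{eq:Phi}, so $(d,\mu)$ does not occur in $Y$. Thus $(d+1,\mu)$ occurs in $S^j\fg\otimes L[-2j]$ for some $j\geq1$. So some $(d+1-2j,\mu')$ occurs in $L$, with $\mu-\mu'$ a sum of at most $j$ roots. Its value of $\Phi$ is at most $\Phi(d,\mu)+1-j$, which contradicts minimality. Now (iv) follows from the claim and \eqref{eq:Phi}, because $d+2j+\ell(\lambda)\geq\Phi(d,\mu)+j+|\lambda|$.

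Finally (v) follows from (iv), as $|\mu|\geq|\lambda|-j$.
\end{proof}

\section{The vanishing range}\label{sec:vanishing}

Write $h=(q+1)e+i$ with $0\leq i\leq q$, and put $g:=q+1-i$ and $q':=q/p$. Let
\[\gm(u,t):=(u+t,\ p^{r-1}u,\ \ldots,\ p^2u,\ pu),\qquad R(u,t):=R_{\gm(u,t)}.\]
For $r=1$ this sequence has the single entry $u+t$.

\begin{theorem}\label{thm:vanishing}
For all $n$ and $\gm$ we have $\low R_\gm\geq2h-4h/(q+1)$. Under the hypotheses of Theorem \ref{thm:main} we have $\low R_\gm\geq2h-4e$, unless $\gm$ is a rotation of $\gm(e+1,t)$ with $t\geq0$ and $g+t\leq3$. In that case $\low R_\gm\geq2(q-1)(e+1)+t-g$.
\end{theorem}

We first record when all but one of the groups $\GL(V_s)$ may be taken to have large rank.

\begin{lemma}\label{lem:run}
Suppose that $r>1$, $e\geq2p$, all $z_s\geq0$, $m_0\leq e+q$, and $m_{r-1}\leq p(e+2)$. Then $2m_s+2\leq n$ for all $s$, and $m_s+pm_{s+1}\leq n$ for $s\neq0$. Moreover $R_\gm$ is $\Rel$ of the pair obtained from
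\[(\Psi_{m_1}\cdots\Psi_{m_{r-1}}S_{D,D'})(C,C'),\]
taken in degree $m_0$ in $(D,D')$, by applying $T$ in $(D,D')$ and $T(-)^{(1)}$ in $(C,C')$. In particular $R_\gm=0$ unless $p^{r-s}\mid m_s$ for $1\leq s\leq r-1$.
\end{lemma}

\begin{proof}
For $1\leq s\leq r-1$ we have $m_s\leq p^{r-s}(e+2)$. The tightest of the inequalities is $m_{r-1}+pm_0\leq p(2e+q+2)\leq(q+1)e-1$, which holds since $e\geq2p$ and $q\geq5p$. By \eqref{eq:stable} we may thus give each $V_s$ with $s\neq0$ dimension $N$ in the modules \eqref{eq:edge}. Taking cohomology of $\GL(V_{r-1}),\ldots,\GL(V_1)$ in turn gives the formula. The last claim follows from Lemma \ref{lem:psi}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
In \eqref{eq:terms} put $\nu=\lambda^0$ and $m=m_0$, and replace $\nabla_\nu$ in the first factor by $\nabla'_\nu$ or by $\nabla''_\nu$. Suppose the result has cohomology in degree $2h-\sigma$, with $\sigma\geq0$.

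\smallskip\noindent\textbf{The terms with $\nabla'_\nu$.}
Here $v=m/p$ is an integer. Let $z=z_1+\cdots+z_{r-1}$, so that $m_1\geq qv-q'z$. Lemma \ref{lem:twisted} and \eqref{eq:A1} give
\[\sigma\leq4v-2z\qquad\text{and}\qquad2h-\sigma\geq h+(2q-6)v-2(q'-1)z.\]
Eliminating $z$ yields $h\geq(2q-4q'-2)v+q'\sigma$. As $v\geq\sigma/4$, this implies $\sigma\leq4h/(q+1)$. If $\sigma>4e$ then $v\geq e+1$, so $h\geq(2q-2)(e+1)-3q'$. For $e\geq1$ this contradicts $h<(q+1)(e+1)$.

\smallskip\noindent\textbf{The terms with $\nabla''_\nu$, for $r=1$.}
By Proposition \ref{prop:acyclic}(i) and (iii) we have $t:=m-l\geq0$ and $2h-\sigma\geq d_0+2t$, that is, $\sigma\leq4l-x$. Also $(p+1)l+t=h+x$, so $\sigma\leq4h/(p+1)$ and $l\leq e+1$. If $\sigma>4e$ then $l=e+1$ and $g+t=x\leq3$. This is the exceptional case, with the stated bound.

\smallskip\noindent\textbf{The terms with $\nabla''_\nu$, for $r>1$.}
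Put
\[u=m_{r-1}/p\leq m,\qquad y=m_1-l\geq0,\qquad\pi=x+2(y+z_1+\cdots+z_{r-2}).\]
Apply Proposition \ref{prop:acyclic}(v) to the first factor of \eqref{eq:terms}, \eqref{eq:A2} to the last, and \eqref{eq:A1} to the others. This gives $\sigma\leq4u-\pi$. On the other hand
\[qu+m-h=x+py+\sum_{s=1}^{r-2}p^{s+1}z_s\leq q'\pi/2.\]
Together these imply $\sigma\leq4h/(q+1)$.

Now suppose that $\sigma>4e$ and $e\geq2p$. Then $\pi<4(u-e)$, so
\[m+(q-2q')(u-e)<e+q.\]
Hence $m<e+q$ and $e<u<e+2$, and Lemma \ref{lem:run} applies. If $R_\gm\neq0$, it shows that $u$ is an integer and that $p$ divides $z_1,\ldots,z_{r-2}$. So $u=e+1$ and $\pi\leq3$, these $z_s$ vanish, and $y\leq1$. If $y=0$ then $\gm=\gm(e+1,t)$ with $g+t=x\leq3$, and $\sigma\leq4u-x$ is the stated bound.

Suppose that $y=1$. By Lemma \ref{lem:run}, $R_\gm$ is built from complexes $\Rel(\nabla_\nu\otimes T(B_\nu)^{(1)})$, where $B_\nu$ is $p$-divisible of degree $m_1=l+1$. By Lemma \ref{lem:absolute}, $T(B_\nu)$ is built from $\nabla_{\lambda^*}[-c]$ with $c\geq\ell(\lambda)+2m-4u$. We have dealt with $\nabla'_\nu$. The contribution of $\nabla''_\nu$ is built from
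\[\RG\big(\GL_n;S^j\fg\otimes\nabla_\mu\otimes T(B_\nu)\big)[-d-2j],\qquad(d,\mu)\text{ occurring in }L.\]
By Proposition \ref{prop:acyclic}(iv) this lies in degrees $\geq2h-4e$, unless $j\leq2$ and $|\mu|<m_1$. In that case the coefficients are built from bifunctors of degree $\leq2m_1+1\leq n$, so we may replace $n$ by $N$. As $S^j\fg$ is a summand of $\fg^{\otimes j}$, the complex then vanishes by Lemma \ref{lem:psi}(iii). Thus $\low R_\gm\geq2h-4e$.
\end{proof}

\section{Sharpness}\label{sec:sharp}

We now assume the hypotheses of Theorem \ref{thm:main}. We study $R(u,t)$ in two cases:
\begin{enumerate}[(a)]
\item $u=e$ and $t=i\leq q-1$;
\item $u=e+1$, $t\leq1$, and $g+t\leq3$.
\end{enumerate}
Put $m=u+t$ and $x=qu+m-h$, so that $x=0$ in case (a) and $x=g+t$ in case (b). In both cases $2m\leq h$. For $B$ of degree $m$ let
\[Z(B):=\Rel(T(B)\otimes M_u^{(r)}),\qquad B_t:=M_u\otimes S^t\fg,\qquad d_0:=2(q-1)u-x.\]
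For $r=1$ this agrees with the notation of Proposition \ref{prop:acyclic}, with $l=u$. Since $q(u-1)+m\leq n$, Lemmas \ref{lem:level}(ii), \ref{lem:minors} and \ref{lem:koszul} give
\begin{equation}\label{eq:discard}
\Rel\big(T(B)\otimes(\nabla_\alpha\boxtimes\nabla_\beta)^{(r)}\big)=0\quad\text{if }|\alpha|=|\beta|\leq u\text{ and }(\alpha;\beta)\neq\omega_u.
\end{equation}

\subsection{Determinantal computations}

\begin{lemma}\label{lem:shift}
If $m>2x-2$ then
\[Z(B)\simeq\RHom\big(B^\sharp,\Lambda^\bullet(C\otimes C')\otimes I_{m-x}\big)[-2(q-1)u],\]
where the Koszul complex has $\Lambda^c$ in degree $-c$. Only the terms $c\leq x$ contribute, so $\low Z(B)\geq d_0+\low B$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:koszul} it suffices to find an $S(C\otimes C')$-linear map
\begin{equation}\label{eq:shift}
\Rel(S_{C,C'}\otimes M_u^{(r)})\longrightarrow I_{m-x}[-2(q-1)u]
\end{equation}
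which is an equivalence in each degree $m-c\leq m$ of $(C,C')$.

By Lemma \ref{lem:minors} and (R3), the source is computed from the complexes $\RHom(\Delta_{\kappa/\rho},\Lambda^{u(r)})$ with $|\rho|=m-c$ and $\ell(\kappa)\geq h$. Such a $\kappa$ has at most $x-c$ boxes outside its first column. If $\kappa/\rho$ has a component which misses the first column, the complex vanishes by (R3). A component meeting both of the first two columns would force at least $|\rho|/2+1>x-c$ boxes of $\kappa$ outside the first. So $\kappa$ is $\rho$ with $qu$ boxes added to its first column. By (R4), both sides of \eqref{eq:shift} are thus concentrated in degree $2(q-1)u$, and they have the same dimension. As $I_{m-x}$ is generated by its minors, it is enough to find a map which hits these.

We have $\Rel(S_{C,C'}\otimes S_{D,D'})=I_h\subset S((C\oplus D)\otimes(C'\oplus D'))$. Set the mixed variables to zero. The part of degree $qu$ in $(D,D')$ then lands in $I_{m-x}\otimes S(D\otimes D')$. This defines a map from the source of \eqref{eq:shift} to $I_{m-x}\otimes\cH(M_u^{(r)})$. Its image contains the minors tensored with the Yoneda composite $\Lambda^{u(r)}\to\Lambda^{qu}\to\Lambda^{u(r)}$ of the generator in (R4) and its dual. If this composite is non-zero, we finish by composing with a suitable functional on $\cH(M_u^{(r)})$.

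For $u=1$, the Koszul complex and (R3) show that every class in $\Ext^{2q-2}(I^{(r)},\Gamma^q)$ factors through the first generator. This group surjects onto $\Ext^{2q-2}(I^{(r)},I^{(r)})\neq0$, because functors of degree $q$ have global dimension $2q-2$ \cite{Tot}. So the composite is non-zero. For general $u$, compose with the twists of $I^{\otimes u}\to\Lambda^u$ and $\Lambda^u\to I^{\otimes u}$. By Lemma \ref{lem:level}(i) the two generators stay non-zero, so they become products of generators for $u=1$. The component of the composite indexed by the identity permutation is then the tensor power of the class for $u=1$.
\end{proof}

\begin{proposition}\label{prop:Z}\mbox{}
\begin{enumerate}[(i)]
\item In case (a), $H^{d_0}Z(B_t)\neq0$.
\item In case (b) with $t=0$, we have $Z(B_0)=0$ if $p\nmid u$, and $\low Z(B_0)=2(q-1)u-1$ if $p\mid u$.
\item In case (b) with $t=1$, the group $H^{d_0}Z(B_1)$ is non-zero if $x=2$ and zero if $x=3$.
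\end{enumerate}
\end{proposition}

\begin{proof}
In (i) the group is $\Hom(M_m,B_t)$ by Lemma \ref{lem:shift}, and $M_m\subset M_u\otimes M_t\subset B_t$.

In case (b), $T(B_t)$ is filtered by $\nabla_\nu$ with $\nu=(a,1^{m-a};a',1^{m-a'})$ and $1\leq a,a'\leq t+1$. Let $\rho=(n-1,\ldots,0)$. The entries of $\nu+\rho$ are those of $\rho$, with $n-1+a-m$ and $m-a'$ replaced by $n-1+a$ and $-a'$. By the linkage principle, $\nabla_\nu$ therefore has no $G_1$-cohomology unless $m\equiv0$ or $a+a'-2\equiv x$ modulo $p$. The same holds in rank $N\equiv n$. This proves both vanishing claims when $p\nmid m$. In all remaining cases $m>2x-2$, so Lemma \ref{lem:shift} applies.

The terms of the Koszul complex are good, since $x<p$, and $B_t$ is a tensor product of exterior powers. So we need only apply $\Hom(B_t,-)$ to it. This is the space of weight $(u,t;u,t)$ in the Ringel dual
\[\Hom\big(\Lambda(-\otimes U^*)\boxtimes\Lambda(-\otimes U'^*),-\big),\qquad\dim U=\dim U'=2.\]
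Ringel duality is monoidal, and takes $S^k(C\otimes C')$ to $\Gamma^k(U\otimes U')$ and the minors to $\Gamma^kU\otimes\Gamma^kU'$ (see \cite{Do}). We obtain a subcomplex of $\Lambda[\eta_{ab}]\otimes\Gamma[y_{ab}]$, $a,b\in\{1,2\}$, with $\partial\eta_{ab}=y_{ab}$. With $k=m-x$, its lowest term is $\Lambda^x[\eta_{ab}]\otimes\Gamma^kU\otimes\Gamma^kU'$. We write $y^{[j]}$ for divided powers.

For $t=0$ the whole complex is $\eta_{11}y_{11}^{[u-1]}\mapsto uy_{11}^{[u]}$, which proves (ii). For $t=1$ and $x=3$ the lowest term is spanned by $\eta_{11}\eta_{12}\eta_{21}y_{11}^{[k]}$, which is not a cycle. For $t=1$ and $x=2$ the lowest term contains the non-zero cycle
\[k\,\eta_{12}\eta_{21}y_{11}^{[k]}-\eta_{11}\eta_{21}y_{12}y_{11}^{[k-1]}+\eta_{11}\eta_{12}y_{21}y_{11}^{[k-1]}.\qedhere\]
\end{proof}

\subsection{The extremal graded pieces}

\begin{proposition}\label{prop:pieces}
If $t=0$ then $R(u,0)\simeq Z(B_0)$. In general there is an injection $H^{d_0}Z(B_t)\to H^{d_0+2t}R(u,t)$, which is bijective in case (b).
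\end{proposition}

\begin{proof}
\textbf{The case $r>1$.} Use Lemma \ref{lem:run}. By Lemma \ref{lem:psi}, the complex which appears there is $S_{D,D'}^{(r-1)}\otimes Q_t(D,D')$, with $S_{D,D'}$ taken in degree $u$. We may omit $T$ in the variables $(C,C')$, since by Lemma \ref{lem:koszul} the error has degree at most $qu-p+m\leq n$. By \eqref{eq:discard} only the factor $M_u\otimes M_u$ of the Cauchy filtration contributes. So $R(u,t)\simeq Z(M_u\otimes Q_t)$, and the claims follow from Lemmas \ref{lem:psi}(ii) and \ref{lem:shift}.

\smallskip\noindent\textbf{The case $r=1$.} By Lemma \ref{lem:koszul} and \eqref{eq:discard} we may replace $M_u$ by $\nabla_{\omega_u}$ in the definition of $Z$, and
\begin{equation}\label{eq:discard2}
\Rel(\nu,\lambda)=0\quad\text{if }|\nu|=m,\ |\lambda|=u,\ \lambda\neq\omega_u.
\end{equation}
This settles $t=0$. In general $t<p$, so $B_t$ is self-dual. Let $e_1\in H^2(\GL;\fg^{(1)})$ be the Witt vector class \cite{FS}. Multiplying by $e_1^t$ and then taking matrix coefficients gives a map
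\[\theta\colon Z(B_t)[-2t]\longrightarrow\Rel\big(T(B_t)\otimes T(B_t)^{(1)}\big)\longrightarrow R(u,t).\]
It respects the filtrations by weights $\nu$ of size $m$, and on graded pieces it is
\[\theta_\nu\colon\Rel(\nu,\omega_u)\otimes\Hom(B_t,\nabla_{\nu^*})[-2t]\longrightarrow\Rel(\nu,\nu).\]

Suppose first that $m<pu$, so that $2m\leq n$. We show that the cone of $\theta_\nu$ has no cohomology in degrees $\leq d_0+2t=2h-4u+x$. By Lemma \ref{lem:twisted}, $\nabla'_\nu$ contributes to $\Rel(\nu,\nu)$ only in degrees $\geq2h-4u+4$, and to $\Rel(\nu,\lambda)$ with $|\lambda|=u$ only in degrees $\geq d_0+5$. So we may replace $\nabla_\nu$ by $\nabla''_\nu$. Then $\theta_\nu$ is $\RHom(\Delta_\nu,-)$ applied to
\begin{equation}\label{eq:free}
S^t\fg\otimes\Delta_{\omega_u}\otimes\RHom(\Delta_{\omega_u},Y)[-2t]\longrightarrow Y.
\end{equation}

By Proposition \ref{prop:acyclic}(iii) and \eqref{eq:discard2}, the only dominant weight of size $\geq u$ which can appear in $H^{d_0}(Y)$ or $H^{d_0+1}(Y)$ is $\omega_u$. So in these two degrees the map $\Delta_{\omega_u}\otimes\RHom(\Delta_{\omega_u},Y)\to Y$ is bijective on weights of size $\geq u$. On root spaces, the restriction of $e_1$ to $G_1$ gives the polynomial generators in \eqref{eq:FP}, up to a non-zero scalar \cite{FS}. In the spectral sequence of \eqref{eq:FP}, consider the terms $S^{t-k}\fg\otimes H^*(L)$ with $k\geq1$ and total degree $\leq d_0+2t$. Their weights have size at most $u+t-k+2k/3<m$. Hence on weights of size $\geq m$, the map \eqref{eq:free} is bijective on cohomology in degrees $\leq d_0+2t$ and injective in the next degree. This proves the claim about the cone.

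The only other possibility is case (a) with $u=1$, $m=p$ and $n=2p-1$. It suffices to show that the cones vanish below degree $d_0+2t=2h-4$. For $\nu\neq\omega_p$ the source of $\theta_\nu$ vanishes by Lemma \ref{lem:shift}, and the target vanishes in this range by the proof of Theorem \ref{thm:vanishing}. For $\nu=\omega_p$ the module $\nabla_\nu$ is zero in rank $n$, so $\Rel$ is cohomology in rank $N$. Take $Y=\RG(G_1;\nabla_\nu)^{(-1)}$ in rank $N$, with no shift. Parts (i)--(iii) of Proposition \ref{prop:acyclic} hold for it in the relevant degrees, with the same proofs, and the previous paragraph applies.
\end{proof}

\begin{lemma}\label{lem:lift}
In case (a), the classes of Proposition \ref{prop:pieces} lift to $R_{\leq\gm(u,t)}$. If $t=0$ then $R_{\leq\gm(u,0)}\simeq R(u,0)$.
\end{lemma}

\begin{proof}
Let $\gm'<\gm(u,t)$. If $r>1$ we may assume $m'_s\leq pm'_{s+1}$ for all $s$. Then either $m'_1<q'u$, or else $t>0$ and $m'_0<m$. So $m'_0+pm'_1\leq n$ in both situations of the lemma, and $R_{\gm'}=0$ by \eqref{eq:stable} and Lemma \ref{lem:run}. If $r=1$ and $t=0$ then $R_{\gm'}=0$ by \eqref{eq:stable}.

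There remains case (a) with $r=1$. Let $F_u\subset\bk[\Iso(V^{(1)},V)]$ be the part of degree $\leq2u$. Multiplying by matrix coefficients of $S^t\fg$ and by $e_1^t$ gives a filtered map
\[F_u\otimes S^t\fg[-2t]\longrightarrow F_{u+t}.\]
It is a map of pairs, because the restriction of $e_1$ from $\GL_N$ to $\GL_n$ lies in the summand $\mathfrak{gl}_n^{(1)}$. Since $(p+1)u+t=h$, Lemma \ref{lem:koszul} shows that only the top graded piece of $F_u$ contributes to $\Rel(F_u\otimes S^t\fg)$. It also shows that $Z(B_t)\simeq\Rel(B_t\otimes M_u^{(1)})$, and this maps to that top piece by taking matrix coefficients of $M_u$. Thus $\theta$ factors through $\Rel(F_{u+t})=R_{\leq\gm(u,t)}$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}
By \eqref{eq:delta} we must find $\low R$. Suppose that every $R_\gm$ vanishes below degree $d$, and that some $H^d(R_{\leq\gm})$ is non-zero. Then $\low R=d$, because $R/R_{\leq\gm}$ has no cohomology in degree $d-1$.

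Put $d_1=2(q-1)(e+1)$, so that $2h-4e=d_1+4-2g$. By Theorem \ref{thm:vanishing} and Propositions \ref{prop:Z} and \ref{prop:pieces}, the only graded pieces which can have cohomology below degree $2h-4e$ are rotations of the following:
\begin{enumerate}[$\bullet$]
\item $R(e+1,0)$ for $g\leq2$ and $p\mid e+1$, which starts in degree exactly $d_1-1$;
\item $R(e+1,1)$ for $g=1$, which starts in degree exactly $d_1$;
\item $R(e+1,2)$ for $g=1$, which vanishes below degree $d_1+1$.
\end{enumerate}

If $g\geq3$, or if $g=2$ and $p\nmid e+1$, then none of these is present. Case (a) and Lemma \ref{lem:lift} provide a class in degree $2(q-1)e+2i=2h-4e$, so this is $\low R$.

If $g\leq2$ and $p\mid e+1$, then the first item and Lemma \ref{lem:lift} give $\low R=d_1-1$.

If $g=1$ and $p\nmid e+1$, then all $R_{\gm'}$ with $\gm'<\gm(e+1,1)$ vanish in degree $d_1+1$. So $H^{d_1}R(e+1,1)$ lifts to $R_{\leq\gm(e+1,1)}$, and $\low R=d_1$.

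Subtracting $1$ gives the formula of Theorem \ref{thm:main}.\qed

\subsection{The proof of Corollary \ref{cor:rel}}
The relative homology vanishes below degree $\min(\delta_q(n),\delta_q(n-1)+1)$. The first part of Theorem \ref{thm:vanishing} says that $\delta_q(n)+1\geq\frac{2(q-1)}{q+1}(n+1)$ for all $n$, which gives the first claim. Under the hypotheses of the second, Theorem \ref{thm:main} gives
\[\delta_q(n)\geq\delta_q(n-1)+1=2n-4\lfloor n/(q+1)\rfloor.\]
The relative group in this degree therefore surjects onto $H_{\delta_q(n-1)}(\GL_{n-1}(\bF_q);\bF_p)$, which is non-zero.\qed

\end{document}
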